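\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\numberwithin{equation}{section}

\title[Schr\"odinger ground states in convex planar domains]{Uniqueness and concavity of ground states of the nonlinear Schr\"odinger equation in convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all $\lambda>0$ and $q>1$, the Dirichlet problem for $-\Delta u+\lambda u=u^q$ has exactly one ground state in every bounded convex planar domain. The ground state is nondegenerate and $u^{(1-q)/2}$ is convex. If the boundary is smooth and positively curved, no other positive solution has a single critical point. If such a domain also has two axes of symmetry, there is no other positive solution at all.
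\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Consider the stationary nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
\begin{cases}
-\Delta u+\lambda u=u^q&\text{in $\Omega$},\\
u>0&\text{in $\Omega$},\\
u=0&\text{on $\partial\Omega$},
\end{cases}
\end{equation}
with $q>1$ subcritical. In a ball the solution is radial \cite{GNN}, and Kwong proved in 1989 that it is unique \cite{Kwong}. Uniqueness is conjectured in every bounded convex domain, see \cite{Dancer88,DGP,BFMST}.

For $\lambda=0$ the planar case is now understood. In 1994 Lin \cite{Lin} showed that the \emph{ground state}, that is, the solution of least energy, is unique and that $u^{(1-q)/2}$ is convex. Brasco and Franzina \cite{BF} removed the regularity assumptions on the domain. Very recently, every positive solution has been shown to be a ground state \cite{CLPZZ,BCDT}.

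For $\lambda>0$ the equation is not scale invariant, and the Pohozaev identity used by Lin acquires an interior term of unknown sign. Gallo, Mosconi and Squassina \cite{GMS} constructed one solution for which $u^{(1-q)/2}$ is convex. In Section 1 of their paper they leave open whether this solution is a ground state, and whether the ground state is unique, even in convex planar domains. We answer both questions in the plane.

\subsection{Main results}
A solution of \eqref{NLS} is \emph{nondegenerate} if $-\Delta+\lambda-qu^{q-1}$ has trivial kernel in $W^{1,2}_0(\Omega)$. Our main result is the following.

\begin{theorem}\label{Mth}
Let $\Omega\subset\R^2$ be a bounded convex domain, $\lambda>0$ and $q>1$. Then \eqref{NLS} has exactly one ground state $u$. It is nondegenerate and $u^{(1-q)/2}$ is convex.
\end{theorem}

We call a bounded convex domain \emph{strongly convex} if its boundary is $C^{2,\alpha}$ for some $\alpha>0$ and has curvature $\kappa>0$. In such domains the ground state can be recognised without computing its energy.

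\begin{theorem}\label{Pth}
Let $\Omega\subset\R^2$ be strongly convex, $\lambda>0$ and $q>1$. A solution of \eqref{NLS} is the ground state if and only if it has exactly one critical point.
\end{theorem}

Both theorems rest on a rigidity property of the more general problem
\begin{equation}\label{gen}
-\Delta u=f(u)\ \text{ in $\Omega$},\qquad u>0\ \text{ in $\Omega$},\qquad u=0\ \text{ on $\partial\Omega$}.
\end{equation}
If $\Omega$ is strongly convex, let $x_b(\theta)$ be the boundary point with outer normal $(\cos\theta,\sin\theta)$. The \emph{flux density} of $u$ is
\[
m(\theta)=\frac{|\nabla u|^2}{2\kappa}\big(x_b(\theta)\big).
\]

\begin{theorem}\label{Fth}
Let $f\in C^1([0,\infty))\cap C^\infty((0,\infty))$ and $F(t)=\int_0^tf$. Assume that $f(0)=0$, that $f<0$ on $(0,b)$ and $f>0$ on $(b,\infty)$ for some $b>0$, and that $F(t)\to+\infty$ as $t\to+\infty$. Suppose that $g(t)=F(t)/(tf(t))$ satisfies
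\begin{enumerate}
\item $g$ is non-decreasing on $(b,\infty)$,
\item $g(t')\le g(t)$ whenever $0<t<b<t'$.
\end{enumerate}
For $i=1,2$ let $u_i\in C^2(\overline\Omega_i)$ solve \eqref{gen} in a strongly convex $\Omega_i\subset\R^2$ and have exactly one critical point. If $u_1$ and $u_2$ have the same flux density, then $(\Omega_1,u_1)$ is a translate of $(\Omega_2,u_2)$.
\end{theorem}

\begin{remark}(Motivations)

Lions \cite{Lions} asked whether solutions of \eqref{gen} in convex domains have convex super-level sets. This fails for general $f$ \cite{HNS}. Borrelli, Mosconi and Squassina \cite{BMS} obtained a positive answer for a class of non-negative reactions. Their tool is the transformation $\int F^{-1/p}$, which splits the lower order term of the transformed equation into a function of the solution times a function of its gradient. As observed in \cite{GMS}, this transformation is not defined for \eqref{NLS}, because $F$ changes sign. A similar integral appears in our proof, with the constant of integration in $F$ varying from point to point.
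\end{remark}

\begin{remark}(Assumptions on $f$)

In \cite{BMS} the function $F/f$ is convex and vanishes at the origin, so that $F/(tf)$ is non-decreasing. Conditions (1) and (2) are the form which this weaker property takes when $f$ changes sign.
\end{remark}

\begin{remark}(Comparison with previous results)

Apart from the ball, uniqueness results for $\lambda>0$ have been mostly perturbative. They cover $q$ close to $1$ \cite{GMS}, or large $\lambda$ in symmetric domains \cite{Dancer95}. The theorem of \cite{DGP} on doubly symmetric planar domains concerns $\lambda=0$. Corollary \ref{sym} below gives the same conclusion for all $\lambda>0$ and $q>1$ when the domain is strongly convex.

We do not prove the full planar conjecture. In strongly convex domains, Theorem \ref{Pth} reduces it to the statement that every solution has a single critical point, which we obtain only under symmetry assumptions. We also do not treat $\lambda<0$ or higher dimensions.
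\end{remark}

\subsection{Outline of the proof}
For a constant $P>0$ consider the following transformation, which resembles that of \cite{BMS} with $F$ replaced by $2(P-F)$:
\begin{equation}\label{phi}
\varphi(t,P)=\int_0^t\frac{dr}{\sqrt{2(P-F(r))}}.
\end{equation}
Where $F(u)<P$, the function $v=\varphi(u,P)$ solves the factorised equation
\[
\Delta v=\frac{f(u)}{\sqrt{2(P-F(u))}}\,\big(|\nabla v|^2-1\big).
\]
At a given point the second factor vanishes exactly when $P=\frac12|\nabla u|^2+F(u)$, the classical $P$-function \cite{Sperb}. If $u$ has one critical point, this value of $P$ and the angle $\theta$ of $\nu=-\nabla u/|\nabla u|$ are global coordinates away from that point. In these coordinates the Legendre transform $x\cdot\nu+\varphi(u,P)$ is the $P$-derivative of a function $H$ which solves
\[
-H_{PP}=\K(H_{\theta\theta}+H,\,P),
\]
with $\K$ non-decreasing in its first argument. The flux density determines $H$ at $P=0$. This equation has no scaling symmetry, but conditions (1) and (2) make a suitable rescaling act monotonically on it. A sliding argument then gives Theorem \ref{Fth}.

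Next, given a solution with one critical point, we minimise among convex domains the ground state energy plus an anisotropic perimeter built from its flux density. The ground states of an optimal domain have the same flux density, and the second variation shows that they have one critical point. By Theorem \ref{Fth} the given solution is a ground state and its domain is optimal. It follows that the ground state energy is convex under Minkowski addition. This convexity makes the interior term in the Pohozaev identity vanish, and Lin's argument applies.

Several ingredients are borrowed. The comparison with the ground state of a convex domain having the same flux appears, for $\lambda=0$, in \cite{BCDT}. The variational treatment of such Minkowski problems is in the spirit of Jerison \cite{Jerison}. Counting critical points through the nodal sets of directional derivatives follows Cabr\'e and Chanillo \cite{CC}. Lemma \ref{Lin} is the argument of \cite{Lin}; see also \cite{BF}.

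\subsection{Structure of the paper and notations}
Section \ref{sec2} contains examples and consequences. Section \ref{sec3} collects standard facts, the key inequality for $\varphi$ and a lemma on normal derivatives. The theorems are proved in Section \ref{sec4}.

\medskip
\emph{Notations:} Convex domains are open, bounded and planar. We write $\nu=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta)$; on a boundary, $\nu$ is the \emph{outer} normal. The support function of $\Omega$ is $h_\Omega$, and $u_e=e\cdot\nabla u$. For a function $k$ of $\theta\in\Sp$ we set $\M k=k_{\theta\theta}+k$. The functions $y\cdot\nu$, $y\in\R^2$, are called \emph{first harmonics}. They form the kernel of $\M$, and $\Pi$ is the $L^2$ projection onto them.

\section{Examples and applications}\label{sec2}

\begin{example}\label{power}
Let $f(t)=t^q-\lambda t^r$ with $1\le r<q$ and $\lambda>0$. Then
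\[
g(t)=\frac1{q+1}-\Big(\frac1{r+1}-\frac1{q+1}\Big)\frac{\lambda}{t^{q-r}-\lambda}.
\]
On $(b,\infty)$ this function is increasing and smaller than $1/(q+1)$, while on $(0,b)$ it is larger than $1/(q+1)$. Hence Theorem \ref{Fth} applies, in particular to \eqref{NLS}.
\end{example}

The next statement covers, for instance, all ellipses.

\begin{corollary}\label{sym}
If $\Omega\subset\R^2$ is strongly convex and has two distinct axes of symmetry, then \eqref{NLS} has exactly one solution for every $\lambda>0$ and $q>1$.
\end{corollary}

\begin{proof}
By the moving plane method \cite{GNN}, the derivative of a solution in the direction normal to an axis vanishes only on that axis. The only critical point is therefore the intersection of the axes, and Theorems \ref{Mth} and \ref{Pth} apply.
\end{proof}

\begin{example}
Suppose that a solution as in Theorem \ref{Fth} satisfies the overdetermined condition $|\nabla u|^2=c\,\kappa$ on $\partial\Omega$, with $c$ constant. Its flux density is constant, so every rotation of $\Omega$ is a translate of $\Omega$. Thus $\Omega$ is a disc.
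\end{example}

\section{Preliminaries}\label{sec3}

\subsection{Ground states and nodal sets}
When dealing with \eqref{NLS} we take $f(t)=|t|^{q-1}t-\lambda t$ and set
\[
J(v)=\int\frac12|\nabla v|^2-F(v)\,dx,\qquad E(D)=\inf_{0\ne v\in W^{1,2}_0(D)}\ \max_{\beta>0}J(\beta v).
\]
The maximum equals
\[
\Big(\frac12-\frac1{q+1}\Big)\bigg(\frac{\|\nabla v\|_2^2+\lambda\|v\|_2^2}{\|v\|_{q+1}^2}\bigg)^{\frac{q+1}{q-1}}.
\]
Hence $E$ is translation invariant and non-increasing under inclusion, and $E(D)\to+\infty$ as $|D|\to0$. Comparison with dilations shows that $E$ is continuous on convex domains for the Hausdorff distance.

The infimum is attained, and the ground states are the solutions with $J(u)=E(\Omega)$. For a ground state, the form
\[
Q(\phi,\psi)=\int\nabla\phi\cdot\nabla\psi-f'(u)\,\phi\,\psi\,dx
\]
has exactly one negative eigenvalue on $W^{1,2}_0(\Omega)$, and $Q(u,u)<0$.

In a convex domain, solutions of \eqref{NLS} are smooth in the interior, Lipschitz, and in $W^{2,2}(\Omega)$ \cite{Grisvard}. Almost every boundary point has an interior tangent disc, so $|\nabla u|>0$ a.e.\ on $\partial\Omega$ by the Hopf lemma. In a strongly convex domain, $u\in C^2(\overline\Omega)$ and $|\nabla u|>0$ on all of $\partial\Omega$.

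We use two further facts.
\begin{itemize}
\item[(N)] Let $w\not\equiv0$ solve a linear equation $\Delta w+V_1\cdot\nabla w+V_0w=0$ with smooth coefficients in a planar domain. Near a point where $w=|\nabla w|=0$, the nodal set consists of at least four arcs leaving that point, and $w$ has alternating signs between them \cite{HW}.
\item[(S)] If $k\in C^2(\Sp)$, $\M k>0$ and $\Pi k=0$, then $k>0$. Indeed, $k$ is the support function of a convex body whose Steiner point is the origin, and the Steiner point is interior \cite{Schneider}.
\end{itemize}

\subsection{The transformation $\varphi$}
Let $f$ be as in Theorem \ref{Fth}, and let $M$ be the inverse of the restriction of $F$ to $(b,\infty)$. For $P>0$ we have $F(t)<P$ if and only if $t<M(P)$. For such $t\ge0$ put
\[
\sigma(t,P)=\sqrt{2(P-F(t))},\qquad Z(t,P)=\int_0^t\sigma(r,P)\,dr,\qquad K(t,P)=\int_0^t\frac{dr}{\sigma(r,P)^3}.
\]
With $\varphi$ as in \eqref{phi}, we have $Z_P=\varphi$ and $\varphi_P=-K$. Since $f(M(P))>0$, both $Z$ and $\varphi$ are continuous up to $t=M(P)$. Set
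\[
A(P)=Z(M(P),P),\qquad a(P)=\frac{PA'(P)}{A(P)}.
\]
Then $A'(P)=\varphi(M(P),P)>0$, and $A$ extends continuously to $P=0$ with $A(0)>0$.

We define $\K(z,P)$ for $z<A(P)$ by
\[
\K(z,P)=0\quad\text{if $z\le0$},\qquad \K(Z(t,P),P)=K(t,P)\quad\text{if $0\le t<M(P)$}.
\]
It is non-decreasing in $z$. For $\ell>0$ and $0<p<1$ its rescaling is
\[
\K^\ell(z,p)=\frac{\ell^2}{A(\ell)}\,\K\big(A(\ell)z,\ell p\big),\qquad z<\frac{A(\ell p)}{A(\ell)}.
\]
Conditions (1) and (2) are used only in the following lemma.

\begin{lemma}\label{key}
The function $a$ is strictly increasing. Moreover, let $0<\ell_1<\ell_2$ and $z>0$. If $\K^{\ell_2}(z,p)$ is defined, then so is $\K^{\ell_1}(z,p)$, and
\[
\K^{\ell_1}(z,p)<\K^{\ell_2}(z,p).
\]
\end{lemma}

\begin{proof}
Fix $\ell>0$ and let
\[
\mu=a(\ell)-\tfrac12,\qquad G(t)=\mu\, tf(t)-F(t),\qquad I(t,P)=\int_0^t\frac{G(r)}{\sigma(r,P)}\,dr.
\]
Integration by parts gives $Z=t\sigma+\int_0^trf/\sigma\,dr$. Together with $P=\sigma^2/2+F$, this yields
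\begin{equation}\label{Y}
Y(t,P):=a(\ell)Z-P\varphi=\mu\, t\,\sigma+I.
\end{equation}
In particular
\begin{equation}\label{Istar}
I^*(P):=I(M(P),P)=\big(a(\ell)-a(P)\big)A(P),\qquad I^*(\ell)=0.
\end{equation}

\emph{Step 1: the sign of $G$.} Let $\mu^*=\sup_{(b,\infty)}g$. By (2), $\mu^*$ is finite and $F(t)\le\mu^*tf(t)$ for all $t>0$, with strict inequality near $b$. From $I^*(\ell)=0$ we get
\[
\mu A(\ell)=\int_0^{M(\ell)}\frac{F(r)}{\sigma(r,\ell)}\,dr<\mu^*\int_0^{M(\ell)}\frac{rf(r)}{\sigma(r,\ell)}\,dr=\mu^*A(\ell),
\]
so $\mu<\mu^*$. Now $G=(\mu-g)\,tf$ for $t\ne b$, and $G(b)=-F(b)>0$. By (1) and (2) there is therefore $t_0>b$ such that $G>0$ on $(0,t_0)$, while
\[
N(t):=-\frac{G(t)}{f(t)}=t\,\big(g(t)-\mu\big)
\]
is non-negative and non-decreasing on $[t_0,\infty)$.

\emph{Step 2: monotonicity of $a$.} If $M(P)\le t_0$, then $I^*(P)>0$. If $M(P)>t_0$, the substitution $y=\sigma(r,P)$ gives
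\[
I^*(P)=\int_0^{t_0}\frac{G(r)}{\sigma(r,P)}\,dr-\int_0^{\sigma(t_0,P)}N\big(M(P-y^2/2)\big)\,dy,
\]
which is strictly decreasing in $P$. Thus $I^*(P)>0$ for $0<P<\ell$. By \eqref{Istar}, and since $\ell$ is arbitrary, $a$ is strictly increasing. Consequently $A(\ell p)/A(\ell)$ decreases with $\ell$, which proves the assertion on the domain of $\K^\ell$.

\emph{Step 3: monotonicity of $\K^\ell$.} Let $P=\ell p$, and let $t\in(0,M(P))$ be given by $Z(t,P)=A(\ell)z$. Write $s=\sigma(t,P)$. Differentiating the definition of $\K$ gives $\K_z=s^{-4}$ and $\K_P=K_P-s^{-4}\varphi$. Hence
\[
\frac{A(\ell)}{\ell}\,\partial_\ell\K^\ell(z,p)=\big(2-a(\ell)\big)K+PK_P+s^{-4}\big(a(\ell)Z-P\varphi\big)=Y_{PP}+s^{-4}Y.
\]
Since $\sigma_{PP}+\sigma^{-3}=0$, the term $\mu t\sigma$ in \eqref{Y} does not contribute, and
\[
Y_{PP}+s^{-4}Y=3\int_0^t\frac{G}{\sigma^5}\,dr+s^{-4}I(t,P).
\]
This is positive if $t\le t_0$. If $t>t_0$, we use $\partial_r\sigma=-f/\sigma$ and the monotonicity of $N$ to obtain
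\[
I(t,P)=I^*(P)+\int_t^{M(P)}\frac{Nf}{\sigma}\,dr>N(t)\,s
\]
and
\[
3\int_0^t\frac G{\sigma^5}\,dr\ge-N(t)\int_{t_0}^t\frac{3f}{\sigma^5}\,dr\ge-N(t)\,s^{-3}.
\]
Therefore $\partial_\ell\K^\ell(z,p)>0$ in both cases.
\end{proof}

\subsection{A lemma on normal derivatives}

\begin{lemma}\label{Lin}
Let $\Omega$ be convex and let $w\in W^{2,2}(\Omega)\cap W^{1,2}_0(\Omega)$ solve $\Delta w+Vw=0$ with $V$ bounded. Assume that each of the sets $\{w>0\}$ and $\{w<0\}$ is connected or empty. If
\begin{equation}\label{orth}
\int_{\partial\Omega}\rho\,\partial_\nu w\ (\beta x-y)\cdot\nu=0\qquad\text{for all $\beta\in\R$, $y\in\R^2$},
\end{equation}
for some bounded $\rho$ which is positive a.e., then $w\equiv0$.
\end{lemma}

\begin{proof}
We have $\nabla w\in W^{1,2}(\Omega)$. By absolute continuity on lines, almost every boundary point is the endpoint of a transversal segment along which $w\to0$ and $\nabla w\to(\partial_\nu w)\nu$. Such a point is accessible from $\{w<0\}$ if $\partial_\nu w>0$, and from $\{w>0\}$ if $\partial_\nu w<0$. By the Jordan curve theorem, no four such points have alternating signs of $\partial_\nu w$. Hence $\partial\Omega$ splits into two arcs, one possibly a point, with $\partial_\nu w\ge0$ a.e.\ on one and $\partial_\nu w\le0$ a.e.\ on the other.

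Take a supporting line at each of the two endpoints. If the lines are distinct and parallel to a vector $y\neq0$, let $\xi=y\cdot\nu$. Otherwise let $\xi=(x-y)\cdot\nu$, where $y$ is their intersection point, or one of the endpoints if the lines coincide. By convexity, $\xi\ge0$ on one arc and $\xi\le0$ on the other, and $\xi\ne0$ a.e.\ outside two segments.

Thus $\xi\,\partial_\nu w$ has one sign, and \eqref{orth} forces $\partial_\nu w=0$ a.e.\ on an open arc. The extension of $w$ by zero solves the equation across this arc, so $w\equiv0$ by unique continuation.
\end{proof}

\section{Proof of the main results}\label{sec4}

In the first three subsections $f$ is as in Theorem \ref{Fth}. In the last two we return to \eqref{NLS}.

\subsection{A change of variables}
Let $u\in C^2(\overline\Omega)$ solve \eqref{gen} in a strongly convex $\Omega$. Put
\[
s=|\nabla u|,\qquad P=\tfrac12s^2+F(u),
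\]
and define $\theta\in\Sp$ by $\nabla u=-s\nu$ wherever $s>0$. On $\partial\Omega$ this $\nu$ is the outer normal. From $s^2\nabla\theta=u_{x_1}\nabla u_{x_2}-u_{x_2}\nabla u_{x_1}$ and the equation we get
\begin{equation}\label{CR}
\nabla P=s^2\,(-\theta_{x_2},\theta_{x_1}),\qquad\text{and hence}\qquad \partial_\nu P=-\kappa s^2<0\ \text{ on $\partial\Omega$}.
\end{equation}
Let $P_b(\theta)=P(x_b(\theta))>0$, so that $m=P_b/\kappa$.

\begin{lemma}\label{diffeo}
Suppose that $u$ has exactly one critical point $x_0$, and let $L=F(u(x_0))$. Then $P_b<L$, and $(P,\theta)$ is a $C^1$ diffeomorphism from $\overline\Omega\setminus\{x_0\}$ onto $\{P_b(\theta)\le P<L\}$.
\end{lemma}

\begin{proof}
By \eqref{CR}, the map $\Xi=e^{-P}\nu$ has Jacobian $e^{-2P}s^2|\nabla\theta|^2$ and is locally quasiregular in $\Omega\setminus\{x_0\}$. It is not constant, so it is open and discrete and has positive local degree everywhere \cite{AIM}.

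The boundary is mapped onto the positively oriented curve $e^{-P_b(\theta)}\nu$. Along $\partial B_r(x_0)$ the vector $\nu$ winds once, and $P\to L$ as $r\to0$. Let $(\bar P,\bar\theta)$ satisfy $\bar P\ne L$ and $\bar P\ne P_b(\bar\theta)$. Computing the degree of $\Xi$ on $\Omega\setminus\overline{B_r(x_0)}$ for small $r$, we find that the number of preimages of $(\bar P,\bar\theta)$, with multiplicity, is
\[
\mathbf 1_{\{\bar P>P_b(\bar\theta)\}}-\mathbf 1_{\{\bar P>L\}}.
\]
This number is non-negative, so $P_b\le L$. Since $\Xi$ is open, $(P,\theta)$ is a homeomorphism from $\Omega\setminus\{x_0\}$ onto $\{P_b<P<L\}$. The boundary inequality in \eqref{CR} then gives $P_b<L$.

By \eqref{CR} we have $\Div(s^{-2}\nabla P)=0$. If $\nabla P$ vanished in $\Omega\setminus\{x_0\}$, a level set of $P$ would branch there by (N), which a homeomorphism does not allow. So the Jacobian vanishes nowhere in $\overline\Omega\setminus\{x_0\}$.
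\end{proof}

\subsection{The transformed equation}

\begin{lemma}\label{potential}
In the setting of Lemma \ref{diffeo} there is a function $H(P,\theta)$, of class $C^1$ on $[0,L]\times\Sp$ and $C^2$ on $[0,L)\times\Sp$, with the following properties.
\begin{enumerate}
\item For $0<P<L$ we have $\M H<A(P)$ and $-H_{PP}=\K(\M H,P)$.
\item If $\M H(P,\theta)\le0$, then $H(\cdot,\theta)$ is affine on $[0,P]$.
\item $H(0,\cdot)=-k$, where $k>0$ is determined by $\M k=m$ and $\Pi k=0$.
\item $H(L,\cdot)-A(L)$ and $H_P(L,\cdot)-A'(L)$ are first harmonics.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\R^2$-valued form $P\,dx-\nabla u\,du$ is closed; this is the conservation law for the stress-energy tensor. For its first component,
\[
\partial_{x_2}(P-u_{x_1}^2)+\partial_{x_1}(u_{x_1}u_{x_2})=u_{x_2}\big(\Delta u+f(u)\big)=0,
\]
and the second is analogous. Subtracting this form from $d(Px)$, we obtain $\Gamma\in C^1(\overline\Omega,\R^2)$, unique up to a constant vector, with
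\[
d\Gamma=x\,dP+\nabla u\,du.
\]

On $\{P_b\le P<L\}$ we regard $x$, $u$ and $\Gamma$ as functions of $(P,\theta)$. There $P>0$, $u<M(P)$ and $\sigma(u,P)=s$. Define
\[
H=\nu\cdot\Gamma+Z(u,P).
\]
Since $\nu\cdot\nabla u=-s$, $\tau\cdot\nabla u=0$ and $du=-s\,\nu\cdot dx$, we find
\begin{align*}
dH&=\big(x\cdot\nu+\varphi(u,P)\big)\,dP+\tau\cdot\Gamma\,d\theta,\\
d\big(x\cdot\nu+\varphi(u,P)\big)&=-K(u,P)\,dP+x\cdot\tau\,d\theta,\\
d(\tau\cdot\Gamma)&=x\cdot\tau\,dP-\nu\cdot\Gamma\,d\theta.
\end{align*}
Therefore
\begin{equation}\label{Hid}
H_P=x\cdot\nu+\varphi(u,P),\quad H_{P\theta}=x\cdot\tau,\quad H_{PP}=-K(u,P),\quad \M H=Z(u,P).
\end{equation}

On $\{0\le P\le P_b\}$ we set $\Gamma=\Gamma(x_b)+(P-P_b)x_b$ and $H=\nu\cdot\Gamma$. Because $du=0$ along $\partial\Omega$, here $d\Gamma=x_b\,dP+(P-P_b)\kappa^{-1}\tau\,d\theta$. Thus
\[
H_P=x_b\cdot\nu,\quad H_\theta=\tau\cdot\Gamma,\quad H_{P\theta}=x_b\cdot\tau,\quad H_{PP}=0,\quad \M H=\frac{P-P_b}{\kappa}.
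\]
The two definitions agree to second order on $\{P=P_b\}$, where $u=0$. This gives the $C^2$ regularity, (1) and (2).

At $P=0$ we have $\M H=-m$. We choose the constant in $\Gamma$ so that $\Pi H(0,\cdot)=0$, and (3) follows from (S). Finally, $x\to x_0$ and $u\to M(L)$ uniformly as $P\to L$. So $H$, $H_P$ and $H_\theta$ extend continuously to $P=L$, and (4) holds.
\end{proof}

\subsection{The sliding argument}

\begin{proof}[Proof of Theorem \ref{Fth}]
Let $H_i$ and $L_i$ correspond to $u_i$, with $L_1\le L_2$. The function $k$ is the same for both solutions. For $0<\ell\le L_i$ define on $[0,1]\times\Sp$
\[
H_i^\ell(p,\cdot)=\frac{H_i(\ell p,\cdot)-p\,\Pi H_i(\ell,\cdot)}{A(\ell)}.
\]
By Lemma \ref{potential},
\begin{equation}\label{scaled}
-\partial_p^2H_i^\ell=\K^\ell(\M H_i^\ell,p)\quad\text{for $0<p<1$},\qquad H_i^\ell(0,\cdot)=-\frac{k}{A(\ell)}.
\end{equation}
If $\ell<L_i$, then (S), applied to $1-H_i^\ell(1,\cdot)$, gives $H_i^\ell(1,\cdot)<1$. If $\ell=L_i$, then
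\begin{equation}\label{top}
H_i^{L_i}(1,\cdot)=1,\qquad \frac1{2\pi}\int_{\Sp}\partial_pH_i^{L_i}(1,\theta)\,d\theta=a(L_i).
\end{equation}

We claim that $\psi^\ell:=H_2^{L_2}-H_1^\ell$ is positive for every $\ell\in(0,L_1)$. It is positive at $p=1$. It is also positive at $p=0$, since $k>0$ and $A$ is strictly increasing. As $H_2^{L_2}$ is concave in $p$, it is at least $-k/A(L_2)$. On the other hand $H_1^\ell\to-k/A(0)$ uniformly as $\ell\to0$. So the claim holds for small $\ell$.

If the claim fails, there is $\ell<L_1$ such that $\psi^\ell\ge0$ vanishes at some point $(p,\theta)$ with $0<p<1$. Let $z_1=\M H_1^\ell$ and $z_2=\M H_2^{L_2}$ at this point. There $\M\psi^\ell\ge0$ and $\partial_p^2\psi^\ell\ge0$, so by \eqref{scaled}
\[
z_1\le z_2,\qquad \K^{L_2}(z_2,p)\le\K^\ell(z_1,p).
\]
If $z_2>0$, Lemma \ref{key} gives $\K^\ell(z_1,p)\le\K^\ell(z_2,p)<\K^{L_2}(z_2,p)$, a contradiction. If $z_2\le0$, then $\psi^\ell(\cdot,\theta)$ is affine on $[0,p]$ by Lemma \ref{potential}(2). It vanishes at $p$ together with its derivative, so $\psi^\ell(0,\theta)=0$, again a contradiction. The claim is proved.

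Letting $\ell\to L_1$ we obtain $H_2^{L_2}\ge H_1^{L_1}$, with equality at $p=1$. Comparing the derivatives at $p=1$ and using \eqref{top}, we get $a(L_2)\le a(L_1)$. Hence $L_1=L_2$ by Lemma \ref{key}.

We may now exchange the two solutions, which gives $H_1^{L_1}=H_2^{L_2}$. This means that $H_1-H_2=P\,y\cdot\nu$ for some $y\in\R^2$. In particular $\M H_1=\M H_2$, so the two solutions have the same $P_b$. By \eqref{Hid}, at points with the same coordinates $(P,\theta)$ they take the same value, and these points differ by $y$. Thus $u_1(\cdot+y)=u_2$.
\end{proof}

\subsection{An auxiliary shape optimisation problem}
From now on $f(t)=|t|^{q-1}t-\lambda t$. Let $k>0$ be such that $m=\M k$ is positive and H\"older continuous. We extend $k$ to a convex positively $1$-homogeneous function on $\R^2$ and set
\[
\Per(D)=\int_{\partial D}k(\nu).
\]
For convex $D$ this equals $\int_{\Sp}h_D\,m\,d\theta$, by the symmetry of mixed areas \cite{Schneider}.

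\begin{proposition}\label{shape}
The functional $E+\Per$ has a minimiser $D$ among convex domains. The domain $D$ is strongly convex, and every ground state in $D$ has flux density $m$ and exactly one critical point.
\end{proposition}

\begin{proof}
Along a minimising sequence the diameters are bounded and the areas stay away from zero. After translations, the Blaschke selection theorem gives a minimiser $D$. Let $u$ be a ground state in $D$.

\emph{Step 1: variations.} Given a unit vector $e$ and a Lipschitz function $\chi$, let $\Psi_t(x)=x+t\chi(x)e$. For small $|t|$ the set $D_t=\Psi_t(D)$ is a Jordan domain. Replacing it by its convex hull does not increase $E$. It does not increase $\Per$ either, because arcs are replaced by chords and $k$ is sublinear. Hence, for every $\phi\in W^{1,2}_0(D)$, the $C^2$ function
\[
\mathcal G(t)=\max_{\beta>0}J\big(\beta\,(u+t\phi)\circ\Psi_t^{-1}\big)+\Per(D_t)
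\]
has a minimum at $t=0$. A change of variables gives
\begin{equation}\label{inner}
J(v\circ\Psi_t^{-1})=J(v)+tB(v)+\frac{t^2}2\int_D\frac{v_e^2\,|\nabla\chi|^2}{1+t\chi_e}\,dx,
\end{equation}
where
\[
B(v)=\int_DX(v)\cdot\nabla\chi\,dx,\qquad X(v)=\big(\tfrac12|\nabla v|^2-F(v)\big)e-v_e\nabla v.
\]
For smooth $v$ we have $\Div X(v)=-v_e(\Delta v+f(v))$.

\emph{Step 2: the first variation.} The field $X(u)$ is bounded and divergence free. The divergence theorem on smaller homothetic copies of $D$ therefore gives $|B(u)|\le C\int_{\partial D}|\chi|$.

Write $D$ locally as $\{x_2>\gamma(x_1)\}$ with $\gamma$ convex and Lipschitz. Take $e=(0,1)$ and $\chi$ supported in this chart. Put $\bar\chi(x_1)=\chi(x_1,\gamma(x_1))$ and $\omega(r)=k(r,-1)$, so that $\omega''=m\,(1+r^2)^{-3/2}>0$. The condition $\mathcal G'(0)=0$ reads
\[
B(u)+\int\omega'(\gamma')\,\bar\chi'\,dx_1=0.
\]
Hence $\omega'(\gamma')$ is Lipschitz, and $\partial D$ is $C^{1,1}$. Then $u\in C^{1,\alpha}(\overline D)$, and $|\nabla u|>0$ on $\partial D$ by the Hopf lemma. Now $B(u)=\frac12\int|\nabla u|^2\bar\chi\,dx_1$, so that
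\[
m\,\kappa=\omega''(\gamma')\,\gamma''=\tfrac12|\nabla u|^2\quad\text{on $\partial D$}.
\]
Thus $\kappa$ is positive and H\"older continuous. It follows that $D$ is strongly convex, $u\in C^2(\overline D)$, and the flux density of $u$ is $m$.

\emph{Step 3: the second variation.} For $\phi\in C_c^\infty(D)$, the formula for $\Div X$ gives
\[
B'(u)\phi=\int_D\chi u_e\big(\Delta\phi+f'(u)\phi\big)\,dx=-Q(\chi u_e,\phi).
\]
By density, $B'(u)\phi=-Q(\chi u_e,\phi)$ for all $\phi\in W^{1,2}_0(D)$. In view of \eqref{inner}, the inequality $\mathcal G''(0)\ge0$ becomes
\begin{equation}\label{second}
R(\chi)+Q(\phi,\phi)-2Q(\chi u_e,\phi)+\frac{Q(\phi-\chi u_e,u)^2}{|Q(u,u)|}\ge0.
\end{equation}
Here the last term comes from the maximisation in $\beta$, and
\[
R(\chi)=\int_Du_e^2\,|\nabla\chi|^2\,dx+\int_{\partial D}m\,(\nu\cdot e)^2(\partial_\tau\chi)^2.
\]

We deduce that $u_e$ has at most two nodal domains. Suppose that $U_1,U_2,U_3$ are three of them. Choose $(c_1,c_2)\ne(0,0)$ such that the Lipschitz function
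\[
w=(c_1\mathbf 1_{U_1}+c_2\mathbf 1_{U_2})\,u_e
\]
satisfies $Q(w,u)=0$. Let $\chi_\eps=c_i\min\{|u_e|/\eps,1\}$ in $U_i$ for $i=1,2$, and $\chi_\eps=0$ in the rest of $D$. Then $|u_e\nabla\chi_\eps|$ is bounded uniformly in $\eps$ and vanishes a.e.\ outside $\{0<|u_e|\le\eps\}$. The same holds for $|u_e\partial_\tau\chi_\eps|$ on $\partial D$, where $|\nu\cdot e|\le C|u_e|$. Hence $R(\chi_\eps)\to0$ and $\chi_\eps u_e\to w$ in $W^{1,2}(D)$ as $\eps\to0$. In the limit, \eqref{second} gives
\[
2Q(w,\phi)\le Q(\phi,\phi)+\frac{Q(\phi,u)^2}{|Q(u,u)|}\qquad\text{for all $\phi\in W^{1,2}_0(D)$}.
\]
The left side is linear in $\phi$ and the right side is quadratic, so $Q(w,\phi)=0$ for all $\phi$. Thus $w\not\equiv0$ solves $\Delta w+f'(u)w=0$ and vanishes in $U_3$. This contradicts unique continuation.

\emph{Step 4: critical points.} By (N) and the Jordan curve theorem, a point of $D$ with $u_e=|\nabla u_e|=0$ would produce three nodal domains. So there is no such point, for any $e$.

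In particular every critical point of $u$ is nondegenerate. At such a point $\nabla P=0$ and, by the Cayley--Hamilton theorem,
\[
D^2P=(D^2u)^2-\Delta u\,D^2u=-(\det D^2u)\,\mathrm{Id}.
\]
Hence $\nabla P$ has index $+1$ there. At a point where $\nabla u\ne0$, the choice $e=\tau$ gives $u_e=0$ and $\nabla u_e=-s\nabla\theta$. So $\nabla\theta\ne0$, and $\nabla P\ne0$ by \eqref{CR}. Finally $\nabla P$ points inward on $\partial D$, so its indices add up to $1$. Therefore $u$ has exactly one critical point.
\end{proof}

\subsection{Conclusion}
We need the following existence result, which we state in the plane and after multiplying the solution by a constant.

\begin{proposition}[\cite{GMS}, Theorem 1.2]\label{GMSprop}
For every convex domain $\Omega$, every $\lambda>0$ and every $q>1$, problem \eqref{NLS} has a solution $u$ such that the Hessian of $u^{(1-q)/2}$ is positive definite in $\Omega$.
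\end{proposition}

Such a solution has exactly one critical point.

\begin{proof}[Proof of Theorem \ref{Pth}]
Let $u$ be a solution with one critical point; one exists by Proposition \ref{GMSprop}. Let $m$ be its flux density and let $k$ be given by Lemma \ref{potential}(3). Proposition \ref{shape} provides a minimiser $D$ of $E+\Per$, whose ground states have flux density $m$ and one critical point. By Theorem \ref{Fth} and Example \ref{power}, after a translation $D=\Omega$, and every ground state in $\Omega$ coincides with $u$. So $u$ is the only ground state, which proves both implications.
\end{proof}

\begin{proposition}\label{BM}
For all convex domains $\Omega_0,\Omega_1$ and all $t\in[0,1]$,
\[
E\big((1-t)\Omega_0+t\Omega_1\big)\le(1-t)E(\Omega_0)+tE(\Omega_1).
\]
\end{proposition}

\begin{proof}
By the continuity of $E$ we may assume that $\Omega_0$ and $\Omega_1$ are smooth and strongly convex. Then so is $\Omega=(1-t)\Omega_0+t\Omega_1$. The previous proof shows that $\Omega$ minimises $E+\Per$ for a suitable $m$, that is,
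\[
E(\Omega_i)\ge E(\Omega)-\int_{\Sp}(h_{\Omega_i}-h_\Omega)\,m\,d\theta,\qquad i=0,1.
\]
Since $h_\Omega=(1-t)h_{\Omega_0}+th_{\Omega_1}$, the claim follows by averaging.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Mth}]
Let $\Omega$ be any convex domain. By Proposition \ref{BM} the function $t\mapsto E(t\Omega)$ is convex, so $E(t\Omega)\ge E(\Omega)-c\,(t-1)$ for some constant $c$ and all $t>0$. The energy of $v(\cdot/t)$ in $t\Omega$ is
\[
J_t(v)=\int_\Omega\frac12|\nabla v|^2-t^2F(v)\,dx.
\]
Therefore, for every ground state $u$ and every $\phi\in W^{1,2}_0(\Omega)$, the $C^2$ function
\[
\mathcal E(t,\eps)=\max_{\beta>0}J_t\big(\beta(u+\eps\phi)\big)+c\,(t-1)
\]
has a minimum at $(1,0)$. In particular $\partial_t\mathcal E(1,0)=0$, which means that
\begin{equation}\label{same}
2\int_\Omega F(u)\,dx=c\qquad\text{for every ground state $u$}.
\end{equation}

\emph{Uniqueness.} Let $u_1,u_2$ be ground states. Their difference $w=u_1-u_2$ solves $\Delta w+Vw=0$, where $V$ is the difference quotient of $f$. Since $f$ is strictly convex on $[0,\infty)$, we have $V<f'(u_1)$ on $\{w>0\}$. Hence the form $Q$ of $u_1$ is negative at $w\mathbf 1_U$ for every component $U$ of $\{w>0\}$. As $Q$ has only one negative eigenvalue, there is at most one such component. Using $u_2$, the same holds for $\{w<0\}$.

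The Pohozaev identity, which is valid because $u_i\in W^{2,2}(\Omega)$, and \eqref{same} give
\[
\frac12\int_{\partial\Omega}|\nabla u_i|^2\,(\beta x-y)\cdot\nu=2\beta\int_\Omega F(u_i)\,dx=\beta c,\qquad i=1,2.
\]
Subtracting, we obtain \eqref{orth} with $\rho=|\nabla u_1|+|\nabla u_2|$. Lemma \ref{Lin} yields $u_1=u_2$.

\emph{Nondegeneracy.} Suppose that $0\ne\phi\in W^{1,2}_0(\Omega)$ solves $\Delta\phi+f'(u)\phi=0$. Then $\phi\in W^{2,2}(\Omega)$. It is a second eigenfunction of $Q$, so it has two nodal domains by Courant's theorem. Since $Q(\phi,\cdot)=0$ on $W^{1,2}_0(\Omega)$, we have
\[
\partial_\eps^2\mathcal E(1,0)=0,\qquad \partial_t\partial_\eps\mathcal E(1,0)=-2\int_\Omega f(u)\,\phi\,dx.
\]
The Hessian of $\mathcal E$ at its minimum is positive semidefinite, so $\int_\Omega f(u)\phi\,dx=0$.

The function $\zeta=(\beta x-y)\cdot\nabla u$ belongs to $W^{1,2}(\Omega)$ and solves $\Delta\zeta+f'(u)\zeta=-2\beta f(u)$. Green's formula gives
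\[
\int_{\partial\Omega}\zeta\,\partial_\nu\phi=Q(\zeta,\phi)=2\beta\int_\Omega f(u)\,\phi\,dx=0.
\]
This is \eqref{orth} for $\phi$, with $\rho=|\nabla u|$. Lemma \ref{Lin} gives $\phi\equiv0$, a contradiction.

\emph{Convexity of $u^{(1-q)/2}$.} Let $\Omega_n$ be an increasing sequence of strongly convex domains with union $\Omega$, and let $u_n$ be the ground state in $\Omega_n$, extended by zero. By Theorem \ref{Pth} it is the solution of Proposition \ref{GMSprop}, so $u_n^{(1-q)/2}$ is convex in $\Omega_n$. Since $E(\Omega_n)\to E(\Omega)$, the sequence $(u_n)$ is minimising for $E(\Omega)$. By the compactness of the Sobolev embedding, a subsequence converges in $W^{1,2}_0(\Omega)$ and a.e.\ to a ground state, which must be $u$. As $u$ is positive and continuous, $u^{(1-q)/2}$ is convex in $\Omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

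\bibitem{BCDT} D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, \emph{Uniqueness of positive solutions of the planar Lane--Emden equation on bounded convex domains}, arXiv:2612.01713.

\bibitem{BFMST} D. Bonheure, J. F\"oldes, E. Moreira dos Santos, A. Salda\~na, H. Tavares, \emph{Paths to uniqueness of critical points and applications to partial differential equations}, Trans. Amer. Math. Soc. 370 (2018), 7081--7127.

\bibitem{BMS} W. Borrelli, S. Mosconi, M. Squassina, \emph{Concavity properties for solutions to $p$-Laplace equations with concave nonlinearities}, Adv. Calc. Var. 17 (2024), 79--97.

\bibitem{BF} L. Brasco, G. Franzina, \emph{An overview on constrained critical points of Dirichlet integrals}, Rend. Semin. Mat. Univ. Politec. Torino 78 (2020), 7--50.

\bibitem{CC} X. Cabr\'e, S. Chanillo, \emph{Stable solutions of semilinear elliptic problems in convex domains}, Selecta Math. 4 (1998), 1--10.

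\bibitem{CLPZZ} H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, \emph{Uniqueness of positive solutions of the Lane--Emden equation in smooth convex planar domains}, arXiv:2611.39692.

\bibitem{DGP} L. Damascelli, M. Grossi, F. Pacella, \emph{Qualitative properties of positive solutions of semilinear elliptic equations in symmetric domains via the maximum principle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 631--652.

\bibitem{Dancer88} E. N. Dancer, \emph{The effect of domain shape on the number of positive solutions of certain nonlinear equations}, J. Differential Equations 74 (1988), 120--156.

\bibitem{Dancer95} E. N. Dancer, \emph{On the uniqueness of the positive solution of a singularly perturbed problem}, Rocky Mountain J. Math. 25 (1995), 957--975.

\bibitem{GMS} M. Gallo, S. Mosconi, M. Squassina, \emph{Power law convergence and concavity for the Logarithmic Schr\"odinger equation}, arXiv:2411.01614.

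\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, \emph{Symmetry and related properties via the maximum principle}, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{Grisvard} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

\bibitem{HNS} F. Hamel, N. Nadirashvili, Y. Sire, \emph{Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples}, Amer. J. Math. 138 (2016), 499--527.

\bibitem{HW} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953), 449--476.

\bibitem{Jerison} D. Jerison, \emph{The direct method in the calculus of variations for convex bodies}, Adv. Math. 122 (1996), 262--279.

\bibitem{Kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

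\bibitem{Lin} C.-S. Lin, \emph{Uniqueness of least energy solutions to a semilinear elliptic equation in $\R^2$}, Manuscripta Math. 84 (1994), 13--19.

\bibitem{Lions} P.-L. Lions, \emph{Two geometrical properties of solutions of semilinear problems}, Applicable Anal. 12 (1981), 267--272.

\bibitem{Schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sperb} R. Sperb, \emph{Maximum principles and their applications}, Academic Press, 1981.

\end{thebibliography}

\end{document}
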